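# The Steklov spectrum determines neither genus nor orientability, and convex plane domains can be deformed isospectrally

Claude

*Autonomous unpublished manuscript*

**Abstract.** For each $N\ge1$ we construct one sequence that is the Steklov spectrum of a flat metric on every compact connected surface with $N$ boundary components, orientable or not, except the disc. The exception is necessary. We also construct infinite-dimensional analytic families of pairwise noncongruent, Steklov isospectral, strictly convex plane domains.

## 1. Introduction

Surfaces are smooth, compact and connected, with nonempty boundary. The Steklov spectrum $0=\sigma_0<\sigma_1\le\cdots$ is the spectrum of the Dirichlet-to-Neumann operator.

### Previous results

*Topology.* Girouard, Parnovski, Polterovich and Sher [GPPS] proved that the spectrum determines the number and lengths of the boundary components. They asked whether it determines orientability, and in particular whether it always distinguishes a Möbius band from a disc [GPPS, §1.4]. The genus is invisible to eigenvalue asymptotics (see [LS]). To our knowledge, it was open whether the exact spectrum determines the genus or orientability.

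*Isospectral examples.* Gordon, Herbrich and Webb [GHW] constructed isospectral flat surfaces. Hu, Shi and Tang [HST] recently constructed isospectral pairs of strictly convex analytic plane domains. Both constructions use Sunada's method, which gives finite families of homeomorphic surfaces.

*Compactness.* Isospectral families of plane domains are $C^\infty$-compact. This is due to Jollivet and Sharafutdinov [JS] in the simply connected case and to Jin and Wang [JW1, JW2] in general. These results leave open whether such families are finite, and whether compactness holds for flat surfaces of positive genus.

### New results

**Theorem A.** *For every $N\ge1$ there is a single sequence that is the Steklov spectrum of a smooth flat metric on every surface with $N$ boundary components, orientable or not, other than the disc.*

**Theorem B.** *There is an open ball $\mathcal B$ in real $\ell^\infty$ with the following property. For every small $r>0$ there is a real-analytic map $\tau\mapsto\Phi_\tau$ from $\mathcal B$ to the bounded holomorphic functions on $\{|w|<2\}$, with $\Phi_\tau(w)=w+O(r)$, such that the domains $\Phi_\tau(\mathbb D)$ are strictly convex, pairwise noncongruent, and all have the same Steklov spectrum.*

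**Corollary C.** *Two orientable surfaces carry Steklov isospectral metrics if and only if they have the same number of boundary components and either both or neither is a disc. Orientability is not a spectral invariant, but a Möbius band is never isospectral to a disc.*

**Corollary D.** *Let $\Sigma$ be orientable, of genus at least two, or of genus one with disconnected boundary. Then $\Sigma$ carries a sequence of isospectral flat metrics with no subsequence converging to a metric modulo diffeomorphisms, even in $C^0$.*

The only pairs of topological types we leave undecided consist of the disc and a nonorientable surface with connected boundary and negative Euler characteristic.

### Method

Our argument has parallels with the strategy of Jin and Wang [JW2]. They control the boundary metric by comparing the Dirichlet-to-Neumann operator with those of filled-in surfaces and with $|D|$. They control the conformal class through the conformally invariant normalized determinant and weighted graph Laplacians.

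We follow them in using the normalized determinant, here to construct metrics. We make the comparison with $|D|$ entry by entry, precisely enough to prescribe all but finitely many eigenvalues by choosing the boundary metric. The determinant and a graph Laplacian then govern the remaining eigenvalues. The reduction to $2\times2$ matrices in §5 is modelled on the study of spectral gaps of Hill's operator [KM].

### Conventions

Write $S^1=\mathbb R/2\pi\mathbb Z$, $\oint=\frac1{2\pi}\int_{S^1}$, $D=-\mathrm i\,d/d\theta$ and $\langle k\rangle=\max(1,|k|)$. Matrices are taken in Fourier bases.

A *marked surface* is a surface with a conformal class of metrics and a coordinate $\theta_i\in S^1$ on each boundary circle. Let $E$ be $1/2\pi$ times the Dirichlet integral. For a boundary function, $E$ refers to its harmonic extension. Then $E(f)=\langle\Lambda f,f\rangle$ for an operator $\Lambda$ on $L^2(S^1)^N$, and $\Lambda-|D|$ is smoothing (see [JW2, §2]).

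Given diffeomorphisms $\theta_i=\psi_i(s)$ and numbers $\omega_i>0$, the conformal class contains a flat metric with length element $ds/\omega_i$ on the $i$-th circle. To find it, solve the Poisson equation for the logarithm of the conformal factor with the required boundary values. Its Steklov eigenvalues are those of $E$ relative to $\sum_i\omega_i^{-1}\oint|f_i|^2ds$.

## 2. The determinant

Let $N=1$. On $H=H^{1/2}(S^1)/\mathbb C$, with $\|f\|_H^2=\sum|k||f_k|^2$, write $E(f)=(Af,f)_H$. The operator $A$ is positive and invertible, and $A-1$ is trace class. Put
$$I(\Sigma)=\det A.$$
This is the normalized Steklov determinant of [EW, GG]; see [KK] for a period formula in the orientable case. We prove the facts we need, since we also use nonorientable surfaces. Part (a) uses the symplectic action of circle diffeomorphisms on $H$ [NS].

**Lemma 1.**

(a) *$I(\Sigma)$ does not depend on the marking. In particular, $I=1$ for the disc.*

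(b) *For every metric in the conformal class with boundary length $2\pi$,*
$$I(\Sigma)=\prod_{k\ge1}\frac{\sigma_{2k-1}\sigma_{2k}}{k^2}.$$

(c) *$I(\Sigma)>1$ if $\Sigma$ is a Möbius band or is orientable of positive genus.*

*Proof.* (a) Reflection acts unitarily on $H$, so consider an orientation-preserving change of marking. It replaces $A$ by $\Psi^*A\Psi$, where $\Psi$ is a bounded invertible composition operator. The operator $\Psi^*\Psi$ is the operator $A$ of a marked disc, so it has a determinant, and
$$\det(\Psi^*A\Psi)=\det(\Psi^*\Psi)\det A.$$
Let $J=\operatorname{sgn}D$. The form $(Jf,g)_H=\frac1{2\pi\mathrm i}\int\bar g\,df$ is coordinate independent, so $\Psi^*J\Psi=J$. Hence $(\Psi^*\Psi)^{-1}=J\Psi^*\Psi J$. The positive number $\det(\Psi^*\Psi)$ therefore equals its inverse, and is $1$.

(b) Mark by arc length. On mean-zero functions set $K=\Lambda-|D|$ and $\Lambda_t=|D|+tK$, with eigenvalues $\sigma_j(t)$. For almost every $t\in[0,1]$, first-order perturbation theory gives
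$$\sum_j\frac{\sigma_j'(t)}{\sigma_j(t)}=\operatorname{Tr}(K\Lambda_t^{-1})=\frac d{dt}\log\det\big(|D|^{-1/2}\Lambda_t|D|^{-1/2}\big).$$
Since $K$ is trace class, $\sum_j|\sigma_j'|/\sigma_j$ is uniformly bounded. Integrate in $t$.

(c) A Möbius band is conformal to $([-T,T]\times S^1)/((t,\theta)\sim(-t,\theta+\pi))$ for some $T>0$. The eigenvalue on $e^{\pm\mathrm ik\theta}$ is $k\coth kT$ for odd $k$ and $k\tanh kT$ for even $k$. Thus
$$I^{1/2}=\prod_{j\ge1}\frac{\tanh 2jT}{\tanh(2j-1)T}>1.$$

Now let $\Sigma$ be orientable, and let $u,v$ be the harmonic extensions of $f,g$. Stokes' theorem gives
$$|(Jf,g)_H|=\frac1{2\pi}\Big|\int du\wedge d\bar v\Big|\le E(f)^{1/2}E(g)^{1/2}.$$
So $B=A^{-1/2}JA^{-1/2}$ is a self-adjoint contraction, and $I^{-2}=\det B^2\le1$.

If $I=1$, then $B$ is unitary. Every nonconstant $f$ then attains equality above for some nonconstant $g$, so $*du$ is always exact. Suppose the genus is positive, and take a closed nonexact real form supported in the interior. Subtracting the differential of a function vanishing on the boundary, we get a harmonic nonexact form $\eta$ with zero tangential part. Exactness of $*du$ gives
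$$0=\int_\Sigma\eta\wedge *du=\int_{\partial\Sigma}f\,{*\eta}\quad\text{for all }f.$$
The holomorphic form $\eta+\mathrm i{*\eta}$ thus vanishes on the boundary, hence everywhere. This is a contradiction. ∎

## 3. Long collars

A *core* $\mathcal C$ is a marked surface with a metric of the form $d\theta_i^2+dt^2$ near each boundary circle. Let $\mathcal C(T)$ be obtained by attaching cylinders $S^1\times[0,T_i]$ along $t=0$, with $T_{\min}=\min_i T_i\ge1$. Write its operator as $\Lambda=|D|+K$.

**Lemma 2.** *With an absolute constant $C$,*
$$|K_{(i,m),(j,n)}|\le C\langle m\rangle^{1/2}\langle n\rangle^{1/2}e^{-(|m|+|n|)T_{\min}}.$$
*For a fixed core, each entry is continuous in $T$.*

*Proof.* For $\alpha=(i,m)$, let $u_\alpha=e^{\mathrm im\theta}\sinh(|m|t)/\sinh(|m|T_i)$ on the $i$-th cylinder, extended by zero. For $m=0$, read all formulas as limits. These functions are $E$-orthogonal, and $E(u_\alpha)=|m|\coth(|m|T_i)$.

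The harmonic function with the same boundary values is $u_\alpha-\Pi u_\alpha$, where $\Pi$ is the $E$-orthogonal projection onto $H_0^1$. If $v\in H_0^1$ has $m$-th Fourier coefficient $v_\alpha$ on the $i$-th circle $t=0$, then
$$|E(v,u_\alpha)|=\frac{|m||v_\alpha|}{\sinh(|m|T_i)},\qquad E(v)\ge|m|\coth(|m|T_i)|v_\alpha|^2.$$
Hence $E(\Pi u_\alpha)\le2|m|/\sinh(2|m|T_i)$. The bound follows from
$$\Lambda_{\alpha\beta}=E(u_\beta,u_\alpha)-E(\Pi u_\beta,\Pi u_\alpha).$$
Stretching the cylinders slightly changes Dirichlet integrals by factors close to $1$, which gives continuity. ∎

For small $r>0$, let $\mathcal K$ be the complex Banach space of matrices with norm
$$\|K\|=\sup r^{-2(|m|+|n|)}|K_{(i,m),(j,n)}|.$$
Call $K$ *real* if it is self-adjoint and commutes with complex conjugation of functions. Let $K^0$ denote the block $m=n=0$. When $e^{-T_{\min}/2}\le r^2$, Lemma 2 shows that $K\in\mathcal K$ depends continuously on $T$ and that
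$$\|K-K^0\|\le Ce^{-T_{\min}/2}.\tag{1}$$

## 4. The operator in arc length

Let $b=(b_n)_{n\ge0}$ and $b^*=(b_n^*)_{n\ge0}$ be independent complex sequences with
$$\sup\langle n\rangle^3|b_n|<\varepsilon_0,\qquad\sup\langle n\rangle^3|b_n^*|<\varepsilon_0,$$
where $\varepsilon_0$ is a small absolute constant. From now on, a star on a function of $(b,b^*)$ means that $b$ and $b^*$ are interchanged. The data are *real* if $b^*=\bar b$. Put
$$P(z)=1+\sum_{n\ge0}b_nz^{n+1},\qquad Y(z)=\frac{P(rz)}{P^*(r/z)},\qquad\psi(s)=s+\mathrm i\log Y(e^{\mathrm is}).$$

For real data and small $r$, the map $\psi(s)=s-2\arg P(re^{\mathrm is})$ is a circle diffeomorphism. In that case set
$$\Psi_{ml}=\oint e^{\mathrm ils-\mathrm im\psi(s)}\psi'(s)\,ds,\qquad M_{kl}=\sum_m|m|\Psi_{-m,-k}\Psi_{ml}.$$
Thus $M$ is the operator $\Lambda$ of the unit disc marked by $s=\psi^{-1}(\theta)$. Define the Grunsky coefficients $c_{kl}$ by
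$$X(z,\zeta)=\sum_{k,l\ge1}b_{k+l-1}z^k\zeta^l,\qquad-\log(1-X)=\sum_{k,l\ge1}c_{kl}z^k\zeta^l.$$
Note that $c_{k1}=c_{1k}=b_k$. Finally, let $w_l=r^{|l|}\langle l\rangle^{-2}$.

**Lemma 3.** *For small $r$, the entries $\Psi_{ml}$ and $M_{kl}$ extend holomorphically in $(b,b^*)$, with $M_{k0}=M_{0l}=0$ and $M_{-k,-l}=M_{kl}^*$. With absolute constants,*
$$\sum_m r^{2|m|}|\Psi_{ml}|\le Cw_l\qquad(l\in\mathbb Z),\tag{2}$$
*and, for $k,l\ge1$,*
$$M_{kl}=k\delta_{kl}+2kl\,r^{k+l+2}\big(b_kb_l^*+O(r^2k^{-3}l^{-3})\big),\tag{3}$$
$$M_{k,-l}=-2kl\,r^{k+l}\big(c_{kl}+O(r^2(k+l)^{-3})\big).\tag{4}$$

*Proof.* Give Laurent series in one or two variables the norm $\sup_n|f_n|r^{-|n|}\langle n\rangle^3$, where $|n|$ is the $\ell^1$ norm of the multi-index. In these dimensions
$$\sum_m\langle m\rangle^{-3}\langle n-m\rangle^{-3}\le C\langle n\rangle^{-3}.$$
So $\|fg\|\le C\|f\|\|g\|$, uniformly for $0<r\le1$. Consequently $Y^{\pm1}-1$ and $\log Y$ have norm $O(\varepsilon_0)$, and $\|Y^m\|\le C^{|m|}$. Expanding the product defining $Y$ shows that its coefficients satisfy
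$$Y_0=1+O(r^2),\qquad Y_n=r^n\big(b_{n-1}+O(r^2n^{-3})\big)\quad(n\ge1).\tag{5}$$

*Proof of (2).* Write $[z^n]$ for coefficient extraction. Integration by parts gives
$$\Psi_{ml}=\frac lm[z^{m-l}]Y^m\quad(m\ne0),\qquad\Psi_{0l}=\delta_{0l}+l\,[z^{-l}]\log Y.$$
These formulas define the extension. Since $\langle l\rangle\le2\langle m\rangle\langle m-l\rangle$, they give $|\Psi_{ml}|\le C(C/r)^{|m|}w_l$. This implies (2).

*Proof of (3).* Coordinate independence of $\int\bar g\,df$ says that $\sum_m m\Psi_{-m,-k}\Psi_{ml}=k\delta_{kl}$. Subtract this from $M_{kl}$ and use $Y(z)^{-1}=Y^*(1/z)$ to get
$$M_{kl}=k\delta_{kl}+2kl\sum_{m\ge1}\frac1m\,[z^{m+k}]Y^m\cdot[z^{m+l}](Y^*)^m.$$
This defines the extension. The $m$-th summand is at most $C^{2m}r^{k+l+2m}k^{-3}l^{-3}$. Applying (5) to the first summand gives (3).

*Proof of (4).* For real data, put $z=e^{\mathrm is}$, $\zeta=e^{\mathrm is'}$ and
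$$U=\frac{e^{-\mathrm i\psi(s)}-e^{-\mathrm i\psi(s')}}{z^{-1}-\zeta^{-1}}=\sum_{m,n\ge0}Y_{-m-n}z^{-m}\zeta^{-n}-\sum_{m,n\ge1}Y_{m+n}z^m\zeta^n.$$
Since $\sum_{m\ne0}e^{\mathrm imx}/|m|=-2\log|1-e^{\mathrm ix}|$, we have
$$\langle Mf,g\rangle=-2\oint\!\!\oint f'(s)\overline{g'(s')}\log\big|e^{\mathrm i\psi(s)}-e^{\mathrm i\psi(s')}\big|\,ds\,ds'.$$
The argument of $U$ is $-\frac12(\psi(s)-s+\psi(s')-s')$, a sum of functions of one variable. Therefore
$$M_{k,-l}=2kl\,[z^k\zeta^l]\log U,$$
which again defines the extension.

By (5), $U=1-X(rz,r\zeta)+U_-+O(r^2)$ in norm. Here $U_-$ has norm $O(\varepsilon_0)$ and contains only monomials $z^{-m}\zeta^{-n}$ with $m,n\ge0$ and $m+n\ge1$. Hence
$$\log U=\log(1-X(rz,r\zeta))+U_-W+O(r^2),\qquad\|W\|\le C.$$
For $k,l\ge1$, the coefficient $[z^k\zeta^l](U_-W)$ is bounded by
$$Cr^{k+l}(k+l)^{-3}\sum_{m+n\ge1}r^{2(m+n)}.$$
This proves (4).

The remaining entries are defined by $M_{-k,-l}=M_{kl}^*$. This is correct for real data, because our formulas have real coefficients in $(b,b^*)$. ∎

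## 5. Prescribing all but finitely many eigenvalues

Lemma 3 suggests that $|b_k|$ controls the centre of the $k$-th pair of eigenvalues and $|c_{kk}|$ controls its gap. We first show that these quantities can be varied independently for $k\ge2$.

### The model problem

Let $\gamma_n=\pi/4$ if $n=1$ or $n$ is even, and $\gamma_n=0$ otherwise. For a small $\varepsilon>0$, set $b_0=b_0^*=a$ and, for $n\ge1$,
$$b_n=\varepsilon n^{-3}e^{x_n+\mathrm i(\gamma_n+y_n)},\qquad b_n^*=\varepsilon n^{-3}e^{x_n-\mathrm i(\gamma_n+y_n)},\qquad y_1=y_2=0.\tag{6}$$
The unknown is $Z=((x_n)_{n\ge1},(y_3,y_5,\dots))$. The parameters are $a$ and $\tau=(y_4,y_6,\dots)$. We allow complex values with $\|Z\|_\infty,\|\tau\|_\infty<1/10$ and $|a|<2\varepsilon$.

Counting the terms of $X^2$, and using the algebra estimate with $r=1$, gives
$$c_{kk}=b_{2k-1}+\frac12\sum_{\substack{n+n'=2k-2\\ n,n'\ge1}}\min(n,n')\,b_nb_{n'}+O(\varepsilon^3k^{-3}).\tag{7}$$
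For $k\ge2$, the number $\varepsilon^{-1}(2k-1)^3c_{kk}$ and its starred version therefore lie within $1/3$ of $1$. Using principal roots, define
$$g_k=\varepsilon^{-1}(2k-1)^3\sqrt{c_{kk}}\sqrt{c_{kk}^*},\qquad g_k^0=g_k|_{Z=\tau=0}>0,$$
$$F(Z,\tau)=\big(e^{x_1}-1,\ (e^{2x_k}-1)_{k\ge2},\ (g_k-g_k^0)_{k\ge2}\big).$$
By Cauchy's estimates, a bounded map into $\ell^\infty$ with holomorphic coordinates is holomorphic. In particular $F$ is holomorphic, and $F(0,0)=0$.

**Lemma 4.** *For small $\varepsilon$, the derivative $\partial_ZF(0,0)$ is invertible on $\ell^\infty$.*

*Proof.* The derivative is block triangular, so it suffices to treat $(y_{2k-1})_{k\ge2}\mapsto(g_k)_{k\ge2}$ at $x=\tau=0$. By (7),
$$g_k=1+\varepsilon\sum_{n+n'=2k-2}t_{nn'}\cos(\gamma_n+\gamma_{n'}+y_n+y_{n'}-y_{2k-1})+O(\varepsilon^2),$$
where $t_{nn'}=\frac12\min(n,n')(2k-1)^3(nn')^{-3}$. The sums $\sum t_{nn'}$ are bounded uniformly in $k$. By Cauchy's estimates, the derivative at $0$ is $\varepsilon L+O(\varepsilon^2)$, where
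$$(Ly)_k=d_ky_{2k-1}+d_k'(y_{2k-1}-y_{2k-3}).$$
Here $d_2=t_{11}>0$ and $d_2'=0$. For $k\ge3$,
$$d_k=\sum_{n,n'\text{ even}}t_{nn'}\ge t_{2,2k-4}\ge\tfrac18,\qquad d_k'=\sqrt2\,t_{1,2k-3}.$$
Both sequences are bounded, so $\sup_k d_k'/(d_k+d_k')<1$. After dividing each row by its diagonal entry, $L$ is inverted by a Neumann series. Since $L$ does not depend on $\varepsilon$, the lemma follows. ∎

Fix such an $\varepsilon$. Constants may now depend on $\varepsilon$ and $N$, but not on $r$ or on any frequency.

### The exact problem

Put $\kappa_k=2k^2(k+1)/(k-1)$. Define the target eigenvalues by
$$\lambda_k^\pm=k+\kappa_k\varepsilon^2k^{-6}r^{2k+2}\pm2\varepsilon k^2(2k-1)^{-3}g_k^0r^{2k}\qquad(k\ge2),$$
$$\lambda_1^+=1+2\varepsilon r^2,\qquad\lambda_1^-=\Big(\lambda_1^+\prod_{k\ge2}\frac{\lambda_k^+\lambda_k^-}{k^2}\Big)^{-1}=1-2\varepsilon r^2+O(r^4).$$

Let $\omega_1=1$, and let $\omega_2,\dots,\omega_N$ be square roots of distinct primes. For $k\ge1$, $l\ge0$ and $(i,k)\ne(j,l)$,
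$$|\omega_ik-\omega_jl|\ge\frac c{\min(k,\langle l\rangle)}.\tag{8}$$
Indeed, $\omega_i^2k^2-\omega_j^2l^2$ is a nonzero integer, and $k,l$ are comparable whenever the left side is less than $1$.

On the $i$-th circle use the data (6) with variables $(Z^i,\tau,a_i)$. For $K\in\mathcal K$ define
$$\mathcal L_{(i,k),(j,l)}=\sqrt{\omega_i\omega_j}\Big(\delta_{ij}M^i_{kl}+\sum_{m,n}\Psi^i_{-m,-k}K_{(i,m),(j,n)}\Psi^j_{nl}\Big).$$
If the data are real and $K$ comes from $\mathcal C(T)$, then $\mathcal L$ is the Dirichlet-to-Neumann operator, in an orthonormal basis, of the flat metric determined by the $\psi_i$ and $\omega_i$.

**Proposition 5.** *There is $\tau_0\in(0,1/10)$ such that, for all small $r$, there are holomorphic maps $Z^i(\tau,a,K)$ on*
$$\|\tau\|_\infty<\tau_0,\qquad\max_i|a_i|<2\varepsilon,\qquad\|K\|<r^4,$$
*with $\|Z^i\|_\infty<1/10$ and the following property. For real arguments the $Z^i$ are real, and the spectrum of $\mathcal L$, with multiplicity, consists of:*

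- *the numbers $\omega_i\lambda_1^+$ and $\omega_i\lambda_k^\pm$, for $1\le i\le N$ and $k\ge2$;*
- *$N$ eigenvalues $\nu_0\le\dots\le\nu_{N-1}$ of size $O(r^2)$;*
- *$N$ eigenvalues $\rho_i=\omega_i+O(r^2)$.*

*If $K=0$, each $M^i$ has the simple spectrum $\{0\}\cup\{\lambda_k^\pm:k\ge1\}$.*

*Proof.* **Step 1: entry bounds.** Write $\mathcal L=\mathcal D+V$ with $\mathcal D=\operatorname{diag}(\omega_i|k|)$. By (2), the contribution of $K$ to an entry is $O(r^4w_kw_l)$. Put $h_0=r^2$ and $h_l=|l|r^{|l|}$ for $l\ne0$. Lemma 3 gives
$$|V_{(i,k),(j,l)}|\le C\min(w_kh_l,\ h_kw_l,\ h_kh_l).\tag{9}$$
Thus $V$ is holomorphic with values in the trace class, with trace norm $O(r^2)$.

**Step 2: reduction to two modes.** Fix $i$, $k\ge1$ and a real $\lambda$ with $|\lambda-k|\le r^k$. Let $\mathcal I=\{(i,k),(i,-k)\}$, and let $\mathcal J$ be the complementary index set. By (8), the diagonal operator $R=(\omega_i\lambda-\mathcal D_{\mathcal J})^{-1}$ is bounded, and its entries are $O(\langle l\rangle)$. By (9), $RV_{\mathcal{JJ}}$ has Hilbert–Schmidt norm $O(r^2)$.

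By the Schur complement formula, $\omega_i\lambda$ is an eigenvalue of $\mathcal L$ exactly when $\lambda-k$ is an eigenvalue of the $2\times2$ matrix
$$S(\lambda)=\omega_i^{-1}\Big(V_{\mathcal{II}}+\sum_{m\ge0}V_{\mathcal{IJ}}(RV_{\mathcal{JJ}})^mRV_{\mathcal{JI}}\Big).$$

The sum $\sum_l\langle l\rangle h_l^2$ is $O(r^2)$, and it is $O(r^4)$ if $l=\pm1$ are omitted. By (9), the $m$-th term of the series is therefore $O(w_k^2(Cr^2)^{m+1})$. Up to $O(r^4w_k^2)$, only the term $m=0$ with intermediate frequency $\pm1$ contributes.

The entries joining $\mathcal I$ to the frequencies $\pm1$ are $O(rw_k)$. They are $O(r^3w_k)$ unless they join frequencies of opposite signs on the same circle. In that case (4) gives
$$M_{k,-1}=-2kr^{k+1}b_k+O(r^3w_k),\qquad M_{-1,k}=-2kr^{k+1}b_k^*+O(r^3w_k).$$
Using (3) and $2k^2+4k^2/(k-1)=\kappa_k$, we obtain, for $k\ge2$,
$$\begin{aligned}S_{++}&=\kappa_kr^{2k+2}b_kb_k^*+O(r^4w_k^2),\\ S_{+-}&=M_{k,-k}+O(r^4w_k^2),\\ S_{-+}&=M_{-k,k}+O(r^4w_k^2).\end{aligned}\tag{10}$$
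For $k=1$ the whole series is $O(r^4)$, so
$$S_{++}=O(r^4),\qquad S_{+-}=-2r^2b_1+O(r^4),\qquad S_{-+}=-2r^2b_1^*+O(r^4).\tag{11}$$

**Step 3: the equations.** For real arguments, $S$ is Hermitian and $S_{++}=S_{--}$. Its eigenvalues are then $S_{++}\pm|S_{+-}|$. Put
$$G_k^\pm=k-\lambda_k^\pm+\Big(S_{++}\pm\sqrt{-S_{+-}}\sqrt{-S_{-+}}\Big)(\lambda_k^\pm).$$
On each circle we solve $G_1^+=0$ and $G_k^\pm=0$ for $k\ge2$.

By (4), (7), (10) and (11), the numbers $-kr^{-2k}S_{+-}$ and $-kr^{-2k}S_{-+}$ lie in a fixed compact convex subset of the open right half-plane. So do $-kr^{-2k}M_{k,-k}$ and $-kr^{-2k}M_{-k,k}$. The principal root is holomorphic and Lipschitz there. Hence, for $k\ge2$,
$$G_k^\pm=\kappa_k\varepsilon^2k^{-6}r^{2k+2}(e^{2x_k}-1)\pm\Delta_k+O(k^{-4}r^{2k+4}),$$
where
$$\begin{aligned}\Delta_k&=\sqrt{-M_{k,-k}}\sqrt{-M_{-k,k}}-2\varepsilon k^2(2k-1)^{-3}r^{2k}g_k^0\\&=2\varepsilon k^2(2k-1)^{-3}r^{2k}\big(g_k-g_k^0+O(r^2)\big).\end{aligned}$$
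The term $\Delta_k$ is the same for both signs, so it cancels exactly in $G_k^++G_k^-$. Also $G_1^+=2\varepsilon r^2(e^{x_1}-1)+O(r^4)$. It follows that
$$\left(\frac{G_1^+}{2\varepsilon r^2},\ \Big(\frac{G_k^++G_k^-}{2\kappa_k\varepsilon^2k^{-6}r^{2k+2}}\Big)_{k\ge2},\ \Big(\frac{G_k^+-G_k^-}{4\varepsilon k^2(2k-1)^{-3}r^{2k}}\Big)_{k\ge2}\right)=F(Z^i,\tau)+\mathcal R^i.$$
The remainder $\mathcal R^i$ is holomorphic in all variables and is uniformly $O(r^2)$ in $\ell^\infty$.

**Step 4: solving them.** Let $L_0=\partial_ZF(0,0)$. Choose $\delta<1/20$ and then $\tau_0$, independently of $r$, so that for $\|\tau\|_\infty<\tau_0$ the map $Z\mapsto Z-L_0^{-1}F(Z,\tau)$ has derivative of norm at most $1/4$ on $\|Z\|_\infty\le\delta$ and moves $0$ by at most $\delta/4$.

By Cauchy's estimates, the $Z$-derivatives of $\mathcal R^i$ are $O(r^2)$ on the product of these balls. For small $r$, the map
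$$(Z^i)_i\longmapsto\big(Z^i-L_0^{-1}(F(Z^i,\tau)+\mathcal R^i)\big)_i$$
is thus a uniform contraction of this product into itself. Its iterates, starting from $0$, are holomorphic in the parameters and real for real parameters. The same holds for their uniform limit, which solves the equations.

**Step 5: counting.** The prescribed eigenvalues are distinct by (8). Choose $C$ with $\|V\|<Cr^2$, and consider the $Cr^2$-neighbourhood of the spectrum of $\mathcal D$. Its components are bounded for small $r$, since a unit interval contains boundedly many points of that spectrum. By continuity along $\mathcal D+tV$, each component contains equally many eigenvalues of $\mathcal L$ and $\mathcal D$.

The points $0$ and $\omega_i$ lie alone in their components, with multiplicities $N$ and $2$. In every other component the prescribed eigenvalues exhaust the count. This gives the list.

If $K=0$, the argument applies to each block separately. The block $M^i$ belongs to a disc, so Lemma 1(a),(b) forces its remaining positive eigenvalue to equal $\lambda_1^-$. ∎

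## 6. Proof of Theorem B

Apply Proposition 5 with $N=1$, $K=0$ and $a=0$, and let $\mathcal B$ be the real ball $\|\tau\|_\infty<\tau_0$. We obtain diffeomorphisms $\psi_\tau$ such that the spectrum of the disc with boundary length element $(\psi_\tau^{-1})'(\theta)\,d\theta$ is independent of $\tau$.

*Realization in the plane.* The function $\psi_\tau(s)-s$ is holomorphic in $(s,\tau)$ and is $O(r)$ on $|\operatorname{Im}s|<3$. The same therefore holds for $\psi_\tau^{-1}(\theta)-\theta$ on $|\operatorname{Im}\theta|<2$. Thus $\log(\psi_\tau^{-1})'=\sum p_me^{\mathrm im\theta}$ with $|p_m|\le Cre^{-|m|}$. Define
$$\Phi_\tau(w)=\int_0^w\exp\Big(p_0+2\sum_{m\ge1}p_m\xi^m\Big)d\xi.$$
This depends analytically on $\tau$, and $\Phi_\tau'=1+O(r)$ on $|w|<2$. For small $r$ it is univalent, and $\operatorname{Re}(1+w\Phi_\tau''/\Phi_\tau')>0$ on $|w|=1$. So $\Phi_\tau(\mathbb D)$ is strictly convex with analytic boundary. For real $\tau$ we have $|\Phi_\tau'(e^{\mathrm i\theta})|=(\psi_\tau^{-1})'(\theta)$, so the domains are isospectral.

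*Noncongruence.* A congruence between the domains with parameters $\tau$ and $\tilde\tau$ induces a conformal or anticonformal automorphism of $\mathbb D$. Under it, the arc-length parameters correspond by $\tilde s=\pm s+s_0$.

The harmonic extension of $e^{\mathrm is}$ to $\mathbb D$ takes the value $\Psi_{01}=-ra=0$ at the origin. It has no other zero: by the Radó–Kneser–Choquet theorem [D, Ch. 3], the harmonic extension of a circle homeomorphism is injective. The same holds for $e^{\mathrm i\tilde s}$. So the automorphism fixes $0$, and
$$\psi_{\tilde\tau}(\pm s+s_0)=\pm\psi_\tau(s)+\text{const}.$$
Since $\psi(s)=s-2\arg P(re^{\mathrm is})$ and $P(0)=1$, we get, for all $n$,
$$\tilde b_ne^{\mathrm i(n+1)s_0}=b_n\ \text{ for the sign }+,\qquad\tilde b_ne^{\mathrm i(n+1)s_0}=\bar b_n\ \text{ for the sign }-.$$

The coefficients with $n=1,2$ all have argument $\pi/4$. The minus sign would give $2s_0\equiv3s_0\equiv-\pi/2\pmod{2\pi}$, which is impossible. The plus sign gives $s_0\equiv0$, hence $\tilde b=b$ and $\tilde\tau=\tau$. ∎

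## 7. Proof of Theorem A for connected boundary

Fix $r$ as in Proposition 5. Here $K^0=0$, since $\Lambda$ annihilates constants. By (1), there is $T_0$ such that $\|K\|<r^4$ for every core and every $T\ge T_0$.

Proposition 5, with $\tau=a=0$, gives a flat metric on $\mathcal C(T)$ with all positive eigenvalues prescribed except $\rho_1$. Lemma 1(b) gives
$$\rho_1=I(\mathcal C(T))\,\lambda_1^-.$$
It remains to realize one value of $I$ in every topological type.

Fix cores $\mathcal C^+$ and $\mathcal C^-$ that are a one-holed torus and a Möbius band. By Lemma 1(c), we can choose
$$1<I_*<\min_\pm I(\mathcal C^\pm(T_0)).$$
Every type other than the disc is represented by a core $\mathcal C$ of the following form. Remove from $\mathcal C^+$ or $\mathcal C^-$ a disc of radius $\delta$ about a fixed interior point $p$. Insert a surface with one boundary circle, and extend the metric arbitrarily.

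Let $\delta\to0$. The harmonic extensions of $e^{\mathrm im\theta}$ to $\mathcal C(T_0)$ are bounded by $1$. Along subsequences they converge smoothly away from $p$, up to the boundary. The singularity at $p$ is removable, so every limit is the harmonic extension to $\mathcal C^\pm(T_0)$. Thus $K$ converges entrywise.

By Lemma 2, the entries of $A-1$ in the orthonormal Fourier basis of $H$ are bounded by $Ce^{-(|m|+|n|)T}$. Entrywise convergence therefore implies convergence in trace norm. Hence $I(\mathcal C(T_0))>I_*$ for small $\delta$.

For the same reason, $I(\mathcal C(T))$ is continuous in $T$ and tends to $1$ as $T\to\infty$. So some $T\ge T_0$ gives $I(\mathcal C(T))=I_*$. ∎

## 8. Proof of Theorem A for $N\ge2$

Set $\tau=0$. For an actual surface $\nu_0=0$, so $2N-1$ eigenvalues remain to be matched. We control $\nu_1,\dots,\nu_{N-1}$ by the collar lengths, and $\rho_1,\dots,\rho_N$ by $a\in[0,\varepsilon]^N$.

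**A graph Laplacian.** For $0<q_1\le\dots\le q_N$, consider the form of a weighted star,
$$Q(v)=\min_{c\in\mathbb C}\sum_iq_i|v_i-c|^2.$$
Let $0=\mu_0<\mu_1\le\dots\le\mu_{N-1}$ be its eigenvalues relative to $\sum|v_i|^2/\omega_i$.

Fix $1\le j\le N-1$. On the subspace $v_{j+1}=\dots=v_N$, of dimension $j+1$, we have $Q\le Cq_j|v|^2$. On the subspace $v_1=\dots=v_{j-1}=v_N=0$, of codimension $j$, we have $Q\ge C^{-1}q_j|v|^2$. By min–max, there is $\Gamma=\Gamma(N)>1$ with
$$q_j/\Gamma<\mu_j<\Gamma q_j.\tag{12}$$
Fix $q_N=\Gamma^{2N-1}$, and let $q_j$ range over $[\Gamma^{2j-1},\Gamma^{2j+1}]$ for $j<N$. On this box the diagonal entries satisfy $0<c_1\le Q_{ii}\le c_2$, with constants depending only on $N$.

**The surfaces.** Fix a sphere $\mathcal C_0$ with $N+1$ holes, with a metric of the form $d\theta_i^2+dt^2$ near the first $N$ circles. Every topological type is represented by a core obtained by gluing a surface into the last hole and extending the metric arbitrarily.

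Set $T_i=1/(tq_i)$, where $t>0$ is now a small parameter. We claim that, for fixed $r$,
$$K=tQ+o(t)\quad\text{in }\mathcal K\text{ as }t\to0,\tag{13}$$
uniformly in $q$ and in the core. Here $Q$ acts on the zero modes.

The block $K^0$ is the energy of locally constant boundary values $v$. Test functions that are constant on the core and linear on the cylinders give $K^0\le tQ$. Conversely, let $m_i$ be the mean of the harmonic extension of $v$ over the inner end of the $i$-th cylinder. Then
$$t\sum_iq_i|v_i-m_i|^2\le K^0(v),\qquad|m_i-m_1|^2\le CK^0(v).$$
The first bound is Cauchy–Schwarz on the cylinders. The second follows from the trace and Poincaré inequalities on the fixed surface $\mathcal C_0$. Taking $c=m_1$ in the definition of $Q$ gives $tQ\le(1+C\sqrt t)^2K^0$. Together with (1), this proves (13).

**The remaining eigenvalues.** Substitute the solution of Proposition 5 into $\mathcal L$. Then $\mathcal L-\mathcal D$ is a holomorphic trace-class function of $(a,K)$.

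At $K=0$, the kernel of $\mathcal L$ consists of the zero modes. The compression of $\mathcal L$ to these modes is always $(\sqrt{\omega_i\omega_j}K^0_{ij})$. First-order perturbation theory and (13) give
$$\nu_j=t\mu_j+o(t).\tag{14}$$

At $K=0$, all positive eigenvalues are simple, and each belongs to one block. Differentiate along $K=tQ$ at $t=0$, and sum the logarithmic derivatives of the positive eigenvalues of block $i$. All these eigenvalues are constant except $\rho_i$. The $i$-th diagonal block of $Q$ becomes, in the coordinate $s$, the rank-one form $Q_{ii}|\oint f\psi_i'\,ds|^2$. Therefore
$$\frac{\dot\rho_i}{\rho_i}=\operatorname{Tr}\big((M^i)^{-1}\dot M^i\big)+Q_{ii}\,\beta_i(a),\qquad\beta_i(a)=\big\langle(M^i)^{-1}(\psi_i'-1),\psi_i'-1\big\rangle.$$
Inverses and traces are taken on mean-zero functions, at $K=0$. The sum converges absolutely because the derivative of $\mathcal L$ is trace class.

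The trace term is the derivative of $\log I$ along a family of marked discs. It vanishes by Lemma 1(a). Since $\rho_i$ is analytic in $(a,K)$ near $[0,\varepsilon]^N\times\{0\}$, (13) gives
$$\log\frac{\rho_i}{\omega_i\lambda_1^-}=tQ_{ii}\beta_i(a)+o(t).\tag{15}$$
The errors in (14) and (15) are uniform in $a$, $q$ and the core. Finally, $M^i=|D|+O(r^2)$ and $\psi_i'-1=-2a_ir\cos s+O(r^2)$, so
$$\beta_i(a)=2a_i^2r^2+O(r^3).$$

**Matching.** Fix $r$ so small that, throughout the box, $Q_{ii}\beta_i<c_1\varepsilon^2r^2$ when $a_i=0$ and $Q_{ii}\beta_i>c_1\varepsilon^2r^2$ when $a_i=\varepsilon$. Consider the $2N-1$ continuous functions of $(q_1,\dots,q_{N-1},a_1,\dots,a_N)$ given by
$$\nu_j-t\Gamma^{2j}\quad(1\le j<N),\qquad\log\frac{\rho_i}{\omega_i\lambda_1^-}-tc_1\varepsilon^2r^2\quad(1\le i\le N).$$
Fix $t$ small, independently of the core. By (12), (14) and (15), each function is negative on the lower face and positive on the upper face of its own coordinate, $q_j$ or $a_i$. By the Poincaré–Miranda form of Brouwer's theorem, they have a common zero.

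At this zero, every eigenvalue has a value that does not depend on the core. This proves Theorem A. ∎

## 9. The corollaries

*Proof of Corollary C.* By [GPPS], a surface isospectral to a disc has connected boundary of the same length. After scaling, Lemma 1(a),(b) gives $I=1$. Lemma 1(c) then excludes Möbius bands and orientable surfaces of positive genus. The other statements follow from Theorem A and the invariance of the number of boundary components. ∎

*Proof of Corollary D.* For these topological types, the piece inserted in §7 or §8 has positive genus, and its metric is arbitrary. Choose it to contain a nonseparating flat cylinder $S^1\times[0,n]$. We obtain isospectral flat metrics $g_n$ whose conformal classes contain these cylinders.

Let $\ell_n$ be the infimum of the $g_n$-lengths of noncontractible loops. The length–area inequality gives
$$\frac n{2\pi}\le\frac{\operatorname{Area}(g_n)}{\ell_n^2}.$$
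The right side would stay bounded along any subsequence converging in $C^0$ modulo diffeomorphisms. ∎
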